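\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\depth}{depth}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}

\title[The Jonsson--Musta\c t\u a conjecture in large characteristic]
{The Jonsson--Musta\c t\u a Conjecture in Large Characteristic via Weighted Blow-ups}
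\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,B)$ be a pair of dimension $n$ over a perfect field of characteristic $p>10^{6n}$. We prove that every valuation computing the log canonical threshold, or any jumping number, of a graded sequence of ideals on $X$ is quasi-monomial. This is the strong form of the Jonsson--Musta\c t\u a conjecture in these characteristics. The same holds for minimizers of the normalized volume and for valuations computing $\alpha$- and $\delta$-invariants. The proof constructs, along a given valuation, one finite sequence of weighted blow-ups which makes the orders of all functions small at once. It uses neither resolution of singularities nor the minimal model program.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main theorem}

Fix a perfect field $k$ of characteristic $p>0$. A \emph{pair} $(X,B)$ consists of a normal $k$-variety $X$ and a $\QQ$-divisor $B$ such that $K_X+B$ is $\QQ$-Cartier. Let $K=k(X)$, and let $\Val_X$ be the set of nontrivial real valuations of $K/k$ with a center on $X$. A valuation is \emph{quasi-monomial} if it is monomial in a regular system of parameters on some birational model. By \cite[Theorem 1.1]{KK05}, this holds exactly when it is \emph{Abhyankar}, meaning that its rational rank and the transcendence degree of its residue field add up to $\dim X$.

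Following Canton \cite{Can20}, we extend the log discrepancy from divisors to $\Val_X$ by means of Frobenius. Choose a non-zero $p^{-1}$-linear map $\Phi\colon K\to K$. It is a rational section of $\omega_X^{1-p}$, and we write its divisor as $(p-1)B_\Phi$. Put
\[
A_e(v,\Phi)=\sup_{\Phi^e(G)\neq0}\frac{v(G)-p^e\,v(\Phi^eG)}{p^e-1},
\qquad A(v,\Phi)=\limsup_{e\to\infty}A_e(v,\Phi),
\]
\[
A_{X,B}(v)=A(v,\Phi)+v(B_\Phi-B).
\]
The last number does not depend on $\Phi$. It is the usual log discrepancy on divisorial valuations, and it agrees with the definition in \cite{JM12} whenever log resolutions exist; see \cite{Can20}.

For a graded sequence $\fa_\bullet$ of non-zero ideals, set $v(\fa_\bullet)=\inf_m v(\fa_m)/m$. The \emph{jumping number} attached to a non-zero ideal $\fq$ is
\[
\lct^{\fq}(X,B;\fa_\bullet)=\inf_{v(\fa_\bullet)>0}\frac{A_{X,B}(v)+v(\fq)}{v(\fa_\bullet)}.
\]
For $\fq=\mathcal O_X$ this is the log canonical threshold. Working on regular schemes of characteristic zero, Jonsson and Musta\c t\u a \cite{JM12} conjectured that some valuation attaining the infimum is quasi-monomial (the weak form), and indeed that all of them are (the strong form). We prove the strong form in large positive characteristic.

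\begin{theorem}\label{main}
Let $(X,B)$ be a pair of dimension $n$ over $k$, and assume $p>10^{6n}$. If $\lct^{\fq}(X,B;\fa_\bullet)$ is finite, then every valuation computing it is quasi-monomial.
\end{theorem}

The bound on $p$ does not depend on $X$, $B$, $\fq$ or $\fa_\bullet$. We have not tried to optimize it. Our argument does not settle the conjecture in small characteristics.

\subsection{Lowering the log discrepancy}

Theorem \ref{main} follows from a statement which involves no ideals: at a valuation that is not quasi-monomial, the log discrepancy descends arbitrarily steeply.

\begin{theorem}\label{descent}
Let $(X,B)$ and $p$ be as in Theorem \ref{main}. Let $v\in\Val_X$ have center $\zeta$ and finite log discrepancy, and assume that $v$ is not quasi-monomial. For every $\ell>0$, there are a valuation $u$ with center $\zeta$ and a number $\gamma>0$ such that
\[
u\le v\le(1+\gamma/\ell)\,u\quad\text{on }\mathcal O_{X,\zeta},
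\qquad A_{X,B}(u)\le A_{X,B}(v)-\gamma .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $v$ computes $c=\lct^{\fq}(X,B;\fa_\bullet)$ and is not quasi-monomial. Apply Theorem \ref{descent} with $\ell>|c|\,v(\fa_\bullet)$. Then $u(\fa_\bullet)>0$ and
\[
A_{X,B}(u)+u(\fq)-c\,u(\fa_\bullet)\le-\gamma+|c|\,v(\fa_\bullet)\,\gamma/\ell<0 .
\]
This contradicts the definition of $c$.
\end{proof}

This deduction applies with $v(\fa_\bullet)$ replaced by any positive function of $v$ that is monotone and homogeneous of degree one. Examples are $\operatorname{vol}(v)^{-1/n}$ \cite{Li18}, and the maximal and expected vanishing orders of an ample line bundle \cite{BJ20}.

\begin{corollary}
Let $(X,B)$ and $p$ be as in Theorem \ref{main}. Consider the normalized volume of a closed point of $(X,B)$ or, for projective $X$, the $\alpha$- or $\delta$-invariant of an ample line bundle, each defined as an infimum over valuations. If the infimum is positive, every valuation attaining it is quasi-monomial. \qed
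\end{corollary}

\subsection{Earlier work and the method}

In characteristic zero, \cite{JM12} proves the conjecture in dimension two. Xu \cite{Xu20} proves the weak form for log canonical thresholds in every dimension, and shows that minimizers of the normalized volume are quasi-monomial. His proof depends on Birkar's boundedness of complements \cite{Bir19}. In positive characteristic, Canton \cite{Can20} proves the existence of computing valuations on regular schemes. To our knowledge, neither form of the conjecture was known in arbitrary dimension under any hypothesis on $p>0$.

Resolution of singularities is known for threefolds \cite{CP19}, and Perry and Schreieder \cite{PS26} have recently sketched a proof for $p$ large relative to the dimension. A log resolution handles one ideal. For a graded sequence one must control infinitely many ideals on the same model. Theorem \ref{uniform} provides this: after one finite sequence of weighted blow-ups along $v$, \emph{every} function $g$ has order at most $v(g)/\ell$, once its monomial part is removed.

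We use weighted toroidal blow-ups \cite{Que22} and the logarithmic order \cite{ATW20}. We also use the principle of \cite{ATW24,McQ20,Que22} that blowing up a maximal admissible center lowers the invariant. Those papers rely on hypersurfaces of maximal contact, which need not exist here, since orders may be divisible by $p$ however large $p$ is. The same failure obstructs Zariski's algorithm along a valuation \cite{Zar40,CM17}. We deal with it as follows.
\begin{enumerate}
\item[(I)] We replace maximal contact by linear forms $az-b$ with coefficients in a perfect closure. They are obtained by taking Frobenius roots of high powers, as for test ideals \cite{BMS08}.
\item[(II)] We approximate $b/a$ by a regular function. The error is detected by differential operators of order at most $1/p$, as in Moh's estimate \cite{Moh87}. This is where we need $p$ to be large.
\item[(III)] Because of (II), the induction must treat differential expressions as well as functions. Their orders are bounded up to an error proportional to their differential degree.
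\end{enumerate}
Section \ref{sec:charts} sets up the blow-ups, \S\ref{sec:center} constructs the center, and \S\ref{sec:uniform} completes the induction. Theorem \ref{descent} is proved in \S\ref{sec:disc}.

\section{Charts and weighted blow-ups}\label{sec:charts}

\subsection{Charts}

A \emph{semivaluation} on a Noetherian local ring is a valuation with values in $[0,\infty]$ which is positive exactly on the maximal ideal $\fm$. It extends uniquely to the completion, by continuity.

\begin{definition}[Charts]
A \emph{chart} is a ring $S=\kappa[[t_1,\dots,t_r,y_1,\dots,y_h]]$, with $r\ge1$ and $\kappa$ a finitely generated field over $k$, together with a semivaluation $v$ for which the $v(t_i)$ are finite and $\QQ$-linearly independent. The $y_j$ are the \emph{ordinary variables}. We write $S[1/t]$ for $S[1/t_1\cdots t_r]$.
\end{definition}

Let $0\ne g=\sum_a g_a(y)t^a\in S[1/t]$, and let $t^a$ be the monomial of least value with $g_a\neq0$. Put
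\[
w(g)=v(t^a),\qquad \ord(g)=\ord_y(g_a).
\]
Then $(w,\ord)$ is a valuation for the lexicographic order. We have $w\le v$, with equality on elements of order $0$. On another chart $S'$ or $S_i$, we write $w',\ord'$ or $w_i,\ord_i$.

Since $S/\fm^N$ has finite length and $v(\fm)>0$, we have:
\begin{equation}\label{finite}
\text{on each module $t^{-b}S$, $v$ takes only finitely many values below any bound.}
\end{equation}

\subsection{Refinements}

We allow three operations on charts.
\begin{enumerate}
\item[(R1)] \emph{Changing} the coefficient field and the ordinary variables.
\item[(R2)] \emph{Adjoining a constant.} Replace $\kappa$ by $\kappa(c)$, for an indeterminate $c$. Set $v(\sum g_ic^i)=\min v(g_i)$ on $S[c]$, and extend by localization and completion.
\item[(R3)] \emph{A weighted blow-up}, defined as follows.
\end{enumerate}

Choose finite weights $0\le\rho_j\le v(y_j)$. Call $y_j$ \emph{extremal} if $\rho_j=v(y_j)$, and let $\xi$ consist of the $t_i$ and the extremal variables. We require each $\rho_j$ to be the value of a Laurent monomial $u_j$ in $\xi$. We take $u_j=y_j$ if $y_j$ is extremal, and $u_j=1$ if $\rho_j=0$.

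By Perron's lemma (\cite{Zar40}, see also \cite{KK05}), finitely many non-negative elements of a finitely generated subgroup of $\mathbb R$ lie in the monoid generated by a positive basis. So the group of Laurent monomials in $\xi$ has a basis $(t',\theta)$ such that the $v(t'_i)$ are positive and independent, $v(\theta_i)=0$, and $k[t',\theta^{\pm1}]$ contains $\xi$ and the $u_j$. Put $y'_j=y_j/u_j$ for the non-extremal variables. The blow-up $S'$ is the completion of $S[t',\theta^{\pm1},y']$ at the center of $v$.

As $S$ is flat over $k[t,y]$, the sequence $t'$ is regular in $S[t',\theta^{\pm1},y']$, with quotient
\begin{equation}\label{fibre}
\kappa[[y_j:\rho_j=0]]\,[\theta^{\pm1},\ y'_j:\rho_j>0].
\end{equation}
Hence $S'$ is a chart with at most $h$ ordinary variables, and $r+h+\trdeg_k\kappa$ is unchanged.

\begin{definition}[Refinements]
A \emph{refinement} $S\to S'$ is a finite sequence of these operations. Its \emph{cost} is the sum, over its weighted blow-ups, of $\max_j\rho_j$.
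\end{definition}

A refinement does not decrease $w$, does not increase $v(\fm)$, and preserves the property of having order $0$. A refinement $S_0\to S_1$ induces a refinement $S_0[[z]]\to S_1[[z]]$ of the same cost.

A blow-up with all weights zero is called a \emph{Perron transform}. It does not change $(w,\ord)$. By Dickson's lemma, a suitable Perron transform writes a given $g\ne0$ as $t^ag_1$, with $g_1\in S$ and $w(g_1)=0$. If $\ord g=0$, then $g_1$ is a unit.

\begin{lemma}[Generic direction]\label{generic}
Let $z$ be an ordinary variable of least value $d$. Adjoin constants $c_j$, replace the other ordinary variables by $y_j-c_jz$, and write the resulting chart as $S_0[[z]]$. Then all its ordinary variables have value $d$. If $g\in S[1/t]$ has order $\mu$, then the coefficient of $z^\mu$ in $g$ has order $0$ and $w$-value $w(g)$.
\end{lemma}

\begin{proof}
The first claim is immediate from (R2). For the second, a non-zero form of degree $\mu$ over $\kappa$ does not vanish at $(c,1)$.
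\end{proof}

\subsection{Logarithmic jets}

Let $g\mapsto\sum_\alpha(D^\alpha g)T^\alpha$ be the universal Hasse--Schmidt derivation of $S/k$ in countably many directions $T_1,T_2,\dots$ (cf.\ \cite{Voj07}). Let $x$ be a separating transcendence basis of $\kappa/k$. Since $(x,t,y)$ is a $p$-basis of $S$, the ring
\[
J(S)=S\big[D^\alpha x_i,\ D^\alpha t_i/t_i,\ D^\alpha y_j:\ \alpha\ne0\big]
\]
is a polynomial ring over $S$ in the listed \emph{jet variables}. It is generated by the $D^\alpha g$ for $g\in S$ and the $D^\alpha t_i/t_i$, so it is functorial for refinements. We grade it by the \emph{differential degree}, giving the listed variables degree $|\alpha|$.

Extend $(w,\ord)$ to $J(S)[1/t]$ by taking the lexicographic minimum over coefficients. This does not depend on the polynomial generators. The $D^\alpha$ extend to $J(S)[1/t]$ by the rule $D^\alpha D^\beta=\binom{\alpha+\beta}{\alpha}D^{\alpha+\beta}$. They preserve the exponent of $t$ in each term, and lower the order in $y$ by at most $|\alpha|$.

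Fix $\varepsilon>0$. For real $m\ge0$, let $J_m(S)$ be the set of $\omega\in J(S)[1/t]$ with $w(\omega)\ge0$ that can be written as
\[
\omega=\sum_{b\in\NN^r}t^{-b}\omega_b,\qquad \omega_b\in J(S),\qquad
(\text{differential degree of }\omega_b)+\varepsilon\,v(t^b)\le m .
\]
Membership in $J_m(S)$ can be checked monomial by monomial. We have $J_0(S)=S$, $J_mJ_{m'}\subset J_{m+m'}$ and $D^\alpha J_m\subset J_{m+|\alpha|}$. A refinement maps $J_m(S)$ into $J_m(S')$.

Let $P(S)$ be the perfect closure of $J(S)[1/t]$, and let $P_m(S)=\bigcup_qJ_{qm}(S)^{1/q}$. Throughout, $q$ denotes a power of $p$. For multi-indices with entries in $\ZZ[1/p]_{\ge0}$, set $D^\alpha a=(D^{q\alpha}a^q)^{1/q}$ for $q\gg0$. The Leibniz rule and the properties above still hold. If $\alpha$ is not integral, $D^\alpha$ kills $J(S)[1/t]$.

The $S[1/t]$-module $P(S)$ has a \emph{standard basis} $(E_\nu)$. It consists of the monomials in $x,t,y$ with exponents in $\ZZ[1/p]\cap[0,1)$, multiplied by monomials in the jet variables with exponents in $\ZZ[1/p]_{\ge0}$. This basis is orthogonal for $(w,\ord)$ and for every monomial valuation: the value of $\sum a_\nu E_\nu$ is the least value of a term.

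\subsection{Estimates for blow-ups}

For a weighted blow-up, $(x,t',\theta,y')$ is a $p$-basis of $S'$. By the Leibniz rule, it follows that
\begin{equation}\label{jets}
J(S')=S'\big[D^\alpha x_i,\ D^\alpha t_i/t_i,\ D^\alpha y_j/u_j\big]
\end{equation}
is a polynomial ring on these generators. Thus $w'$ restricts on $J(S)[1/t]$ to the monomial valuation in which $y_j$ and all $D^\alpha y_j$ have value $\rho_j$. Initial forms below are taken for this valuation.

We say that an ordinary variable $z$ is \emph{prepared} if there are no $c\in\kappa$ and $a\in\ZZ^r$ with $v(z-ct^a)>v(z)$.

\begin{lemma}\label{order}
Let $S\to S'$ be a weighted blow-up, and write the ordinary variables of $S$ as $(y,z)$. Let $G\neq0$ be the coefficient of a monomial in the jet variables in the initial form of $\omega\in J(S)[1/t]$.
\begin{enumerate}
\item[(i)] If all weights are positive, then $\ord'\omega\le\deg_{y,z}G$.
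\item[(ii)] If moreover $z$ is extremal and prepared, then $\ord'\omega\le\deg_yG+\frac12\deg_zG$.
\item[(iii)] If only $z$ has positive weight, and $G=\sum_{i\le l}G_iz^i$ with $G_l\ne0$, then $\ord'\omega\le\ord G_l+l$. If $G$ is monic in $z$, then $\ord'\omega$ is at most the largest multiplicity of a root of $G|_{y=0}\in\kappa(t)[z]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inverting $\xi$ in the graded ring of $S$ gives the ring of Laurent polynomials in $t'$ over \eqref{fibre}. So by \eqref{jets}, $\ord'\omega$ is at most the order of $G$ at the homogeneous prime $\fp$ defined by the center of $v$. This prime contains the variables of weight zero, and meets $\kappa[t^{\pm1}]$ in zero.

A Hasse derivative of $G$, of order $\deg_{y,z}G$ in (i) and of order $\ord G_l+l$ in (iii), is a unit at $\fp$. This gives those two bounds. The last assertion of (iii) follows by restricting to $y=0$.

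In (ii), homogeneity shows that $\fp\cap\kappa(t)[z]$ contains no linear polynomial. If this ideal is zero, argue as in (i) over $\kappa(t,z)$. Otherwise it is generated by an irreducible $Q$ of degree at least $2$. Write $G=Q^iG'$ with $Q\nmid G'$. Then $Q$ has order $1$ at $\fp$ and $i\le\frac12\deg_zG$. Reducing modulo $Q$ shows that $G'$ has order at most $\deg_yG$.
\end{proof}

\begin{lemma}\label{cost}
Let $S\to S'$ be a refinement of cost $\Theta$. Let $\omega\in J(S)[1/t]$ have differential degree at most $m$, and let $g\in S[1/t]$ be one of its coefficients. Then $g$ is an $S'[1/t']$-linear combination of the coefficients of $\omega$ in $J(S')[1/t']$, and
\[
w'(\omega)\le w'(g)+m\Theta .
\]
\end{lemma}

\begin{proof}
It suffices to find a graded $S'$-algebra map $\pi\colon J(S')\to S'[1/t']\otimes_SJ(S)$ which is the identity on $J(S)$, and which sends elements of degree $i$ to polynomials whose coefficients have $w'\ge-i\Theta$. For (R2), send $D^\alpha c$ to $0$. For (R3), use \eqref{jets}. These maps compose, and the bounds add because refinements do not decrease $w$.
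\end{proof}

\section{Admissible forms and the center}\label{sec:center}

\subsection{Statements}

Put $C_h=10^{6h}$. The goal of this section and the next is to prove:

\begin{theorem}[Uniform order reduction]\label{uniform}
Let $S$ be a chart with at most $h$ ordinary variables, and assume $p>C_h$. For all $\varepsilon>0$ and $\ell\ge v(\fm_S)$, there is a refinement $S\to S'$ of cost at most $C_h\ell$ such that
\[
\ord'\omega\le w'(\omega)/\ell+C_hm\qquad\text{for all $m\ge0$ and all }0\ne\omega\in J_m(S).
\]
\end{theorem}

If $S$ has no ordinary variable, all orders vanish and the conclusion holds for every $\ell>0$. From now until the end of \S\ref{sec:uniform}, let $h\ge1$ and $p>C_h$, and assume the theorem for $h-1$. Set
\[
C=C_{h-1},\qquad s=\frac1{3200\,C},\qquad M=\frac8s=25600\,C,\qquad \eta=\frac1{200}.
\]

\begin{proposition}\label{step}
Let $S=S_0[[z]]$ be a chart with at most $h$ ordinary variables, and let $0<d\le v(z)$ be finite. If $S_0$ has an ordinary variable, assume $v(\fm_{S_0})\le d$. Then there are a refinement $S_0\to S_2$ of cost at most $1600\,Cd$, and an element $\phi\in S_2$ with $w_2(\phi)>0$, such that $z'=z-\phi$ satisfies one of the following.
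\begin{enumerate}
\item[(a)] $v(z')\ge\frac{21}{20}d$.
\item[(b)] There is a weighted blow-up $S'$ of $S_2[[z']]$, with all weights at most $\frac{21}{20}d$, such that
\[
\ord'\omega\le\tfrac67\big(w'(\omega)/d+Mm\big)\qquad\text{for all $m\ge0$ and all }0\neq\omega\in J_m(S).
\]
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. Apply the induction hypothesis to $S_0$ with $\ell=1600\,d$. After taking $q$-th roots, we get a refinement $S_0\to S_1$ such that
\begin{equation}\label{base}
\ord_1c\le\frac{w_1(c)}{1600\,d}+Cm\qquad\text{for }0\ne c\in P_m(S_0).
\end{equation}
The chart $S_2$ will be a Perron transform of $S_1$, so we keep the notation $w_1,\ord_1$ on it.

Let $\widetilde S_1$ be the localization of $S_1$ at its elements of order $0$. Any $\phi\in\widetilde S_1$ with $w_1(\phi)>0$ lies in some Perron transform of $S_1$. Hence either (a) holds, or
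\begin{equation}\label{nota}
v(z-\phi)<\tfrac{21}{20}d\qquad\text{for all $\phi\in\widetilde S_1$ with }w_1(\phi)>0 .
\end{equation}
We assume \eqref{nota} and prove (b).

\subsection{Admissible forms}

\begin{definition}[Admissibility]
A linear form $\Lambda=az-b$ is \emph{admissible} if
\[
a,b\in P_s(S_0),\qquad w_1(a)\le d,\qquad w_1(b)\ge w_1(a)+d .
\]
\end{definition}

For instance, $z$ is admissible. For an admissible form, \eqref{base} gives
\begin{equation}\label{orda}
\ord_1a+s\le\tfrac1{1600}+2Cs<\eta .
\end{equation}
Expand $a$ and $b$ in the standard basis of $P(S_1)$. Choose a term $a_0E_0$ of $a$ on which $(w_1,\ord_1)$ is least, and let $b_0E_0$ be the corresponding term of $b$. The non-negative integer $\ord_1a_0$ is less than $1$, so it vanishes. We define
\[
\phi_\Lambda=b_0/a_0\in\widetilde S_1,\qquad
\rho_\Lambda=w_1(b-\phi_\Lambda a)-w_1(a),\qquad
\depth\Lambda=\min\{\rho_\Lambda,\ v(z-\phi_\Lambda)\}.
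\]
Then $w_1(\phi_\Lambda)\ge d$ and $d\le\depth\Lambda<\frac{21}{20}d$. The next lemma controls the error made in replacing $b/a$ by $\phi_\Lambda$.

\begin{lemma}\label{wedge}
If $\rho_\Lambda\le2d$, then $b'=b-\phi_\Lambda a$ satisfies $\ord_1b'+s<\eta$.
\end{lemma}

\begin{proof}
Let $c\mapsto c^*$ be the endomorphism which moves the directions $T_i$ occurring in $a,b$ to new, disjoint directions. It is the identity on functions and commutes with refinements. For $j\in\ZZ[1/p]$ with $0\le j\le1/p$, write $D^j$ for $D^{(j,0,\dots)}$, and set
\[
c_j=a\,D^jb^*-b\,D^ja^*\in P_{2s+1/p}(S_0).
\]
These operators are $\Frac S_1$-linear, so $c_j$ is unchanged when $b$ is replaced by $b'$. Hence $w_1(c_j)\ge w_1(a)+w_1(b')$. We claim that equality holds for some $j$.

Suppose not, and let bars denote initial forms for $w_1$. Then $\bar a\,D^j\bar b'^*=\bar b'\,D^j\bar a^*$ for all these $j$. For $j=0$, this says that $\chi=\bar b'/\bar a$ equals $\chi^*$. So $\chi$ involves no jet variable, and lies in the perfect closure of $\Frac S_1$. The other equations read $D^j(\chi\bar a^*)=\chi D^j\bar a^*$. By the Leibniz rule, they force $D^j\chi=0$ for $0<j\le1/p$.

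Take $q$ minimal with $\chi^q\in\Frac S_1$. If $q>1$, then $\chi^q$ is not a $p$-th power, so $D^{1/q}\chi=(D^1\chi^q)^{1/q}\neq0$. Therefore $q=1$. But then $\bar b'=\chi\bar a$ has a non-zero $E_0$-component, whereas $b'$ has none. This proves the claim.

For a $j$ as in the claim, $w_1(c_j)\le4d$ and $\ord_1c_j\ge\ord_1a+\ord_1b'-1/p$. By \eqref{base} and $p\ge1600\,C$,
\[
\ord_1b'+s\le\tfrac1{400}+C\big(2s+\tfrac1p\big)+\tfrac1p+s\le\tfrac{15}{3200}<\eta.\qedhere
\]
\end{proof}

\subsection{Choice of the center}

\begin{lemma}\label{delta}
There is a number $0<\delta\le v(\fm_{S_1})$ which is the value of an ordinary variable of $S_1$ or of a Laurent monomial in $t$, and which has the following property. For each admissible $\Lambda$, there is $\psi\in\kappa[t^{\pm1}]$ with $w_1(\psi)\ge v(z-\phi_\Lambda)$ such that $z-\phi_\Lambda-\psi$ is prepared or has value at least $v(z-\phi_\Lambda)+2\delta$.
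\end{lemma}

\begin{proof}
Here $\kappa$, $t$ and $r$ refer to $S_1$. If $r=1$, take $\delta=v(\fm_{S_1})$, and subtract terms $ct^i$ as long as this raises the value. By \eqref{nota}, the process stops at a prepared element.

Let $r\ge2$. The coefficients $a_0,b_0$ of all admissible forms lie in a single module $t^{-\beta}S_1$, and $v(a_0)\le d$. By \eqref{finite} and \eqref{nota}, the numbers $v(z-\phi_\Lambda)=v(a_0z-b_0)-v(a_0)$ form a finite set. If $z-\phi_\Lambda$ is not prepared, subtract one term $\psi=ct^i$ that raises its value. Only finitely many exponents $i$ occur, so the new values also form a finite set. The increase is therefore bounded below by a positive constant. As the values of Laurent monomials are dense in $\mathbb R$, a suitable $\delta$ exists.
\end{proof}

Choose an admissible form $\Lambda=az-b$ whose depth $\sigma_0$ is almost maximal:
\begin{equation}\label{max}
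\depth\widetilde\Lambda\le\sigma_0+\eta\delta\qquad\text{for every admissible }\widetilde\Lambda .
\end{equation}
With $\psi$ as in Lemma \ref{delta}, put $\phi=\phi_\Lambda+\psi$, $z'=z-\phi$ and $b'=b-\phi a$. Then
\begin{equation}\label{lambda}
\Lambda=az'-b',\qquad w_1(b')\ge w_1(a)+\sigma_0,\qquad v(z')\ge\sigma_0,\qquad w_1(\phi)\ge d .
\end{equation}
Let $S_2$ be a Perron transform of $S_1$ containing $\phi$.

If $v(z')\le\sigma_0+\frac{11}{10}\delta$, put $\sigma=v(z')$. In this case $z'$ is prepared. Otherwise, let $\sigma$ be a multiple of $\delta$ in $[\sigma_0+\frac1{10}\delta,\ \sigma_0+\frac{11}{10}\delta]$. Set $\tau=\sigma-\sigma_0$.

Let $S'$ be the blow-up of $S_2[[z']]$ with weight $\sigma$ on $z'$, and weight $\delta$ on the ordinary variables $y$ of $S_2$. We have $\sigma<\frac{21}{20}d$, and $\delta\le d$ if there is any variable $y$. So the weights are as required in (b).

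We compare $w'$ with the monomial valuation $w_*$ which gives value $0$ to $y$ and its jets, and value $\sigma_0$ to $z'$ and its jets. It extends $w_1$. Write
\[
\Delta=w'-w_* .
\]
This function is additive on products, and non-negative on $P(S_2[[z']])$. If $c\in\widetilde S_1\otimes P(S_1)$ has differential degree at most $m$, then looking at a monomial which attains $(w_1,\ord_1)$ gives
\begin{equation}\label{slope}
0\le\Delta(c)\le(\ord_1c+m)\,\delta .
\end{equation}

\begin{lemma}\label{bound}
Every admissible form $\widetilde\Lambda=\tilde az-\tilde b$ satisfies $w'(\widetilde\Lambda)\le w_1(\tilde a)+\sigma_0+3\eta\delta$.
\end{lemma}

\begin{proof}
Put $L=w'(\widetilde\Lambda)-w_1(\tilde a)$ and $\tilde\phi=\phi_{\widetilde\Lambda}$. One component of $\widetilde\Lambda$ in the standard basis is $\tilde a_0\widetilde E_0(z-\tilde\phi)$. By \eqref{orda} and \eqref{slope}, $w'(\tilde a_0\widetilde E_0)\le w_1(\tilde a)+\eta\delta$. Orthogonality gives
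\[
v(z-\tilde\phi)\ge w'(z-\tilde\phi)\ge L-\eta\delta .
\]
Since $\tilde b-\tilde\phi\tilde a=\tilde a(z-\tilde\phi)-\widetilde\Lambda$, we also get $w'(\tilde b-\tilde\phi\tilde a)\ge w_1(\tilde a)+L-\eta\delta$. If $\rho_{\widetilde\Lambda}\le2d$, then Lemma \ref{wedge} and \eqref{slope} give $\rho_{\widetilde\Lambda}\ge L-2\eta\delta$. If not, the depth equals $v(z-\tilde\phi)$. In both cases $\depth\widetilde\Lambda\ge L-2\eta\delta$, and \eqref{max} applies.
\end{proof}

\subsection{The order drops}

Fix $0\ne\omega\in J_m(S)$, and put $\lambda=w'(\omega)/d+Mm$. The main estimate is:

\begin{lemma}\label{key}
$\Delta(\omega)\le0.751\,\lambda\tau+0.01\,\lambda\delta$.
\end{lemma}

\begin{proof}
We may assume $\lambda>0$.

\emph{Step 1: reduction to a polynomial in $z$.} Define $F_\alpha$ by
\[
\sum_\alpha F_\alpha T^\alpha=\Big(\sum_\alpha D^\alpha b\;T^\alpha\Big)\Big/\Big(\sum_\alpha D^\alpha a\;T^\alpha\Big),
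\]
where all sums run over \emph{integral} multi-indices. For $\alpha\ne0$, the element $a^{2|\alpha|}F_\alpha$ lies in $P_{(1+2s)|\alpha|}(S_0)$. By the Leibniz rule, $R_\alpha=F_\alpha-D^\alpha\phi$ is given by the same formula with $b'$ in place of $b$. In particular $a^{2|\alpha|}R_\alpha\in P(S_2)$. From \eqref{lambda} and $\Delta(a)\le\eta\delta$, we obtain
\begin{equation}\label{R}
w_1(R_\alpha)\ge\sigma_0,\qquad w'(R_\alpha)\ge\sigma_0-2|\alpha|\eta\delta .
\end{equation}
Put $Z_\alpha=D^\alpha z'$ and $Y_\alpha=D^\alpha z-F_\alpha=Z_\alpha-R_\alpha$. Expand $\omega_1=a^{2\lfloor m\rfloor}\omega$ in both sets of variables:
\[
\omega_1=\sum_\beta g_\beta Y^\beta=\sum_\nu g'_\nu Z^\nu,
\qquad\text{so that}\qquad
g_\beta=\sum_{\nu\ge\beta}\binom\nu\beta g'_\nu R^{\nu-\beta}.
\]
Each $g_\beta$ is a power series in $z$ with coefficients in $P_{2m}(S_0)$. Write $|\beta|$ for the number of factors in $Y^\beta$.

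By the first inequality in \eqref{R}, the $Y^\beta$ are orthogonal for $w_*$. So we can fix $\beta$ with $w_*(g_\beta)+|\beta|\sigma_0=w_*(\omega_1)$. We also have $w'(g'_\nu)+|\nu|\sigma\ge w'(\omega_1)$, and each $Z^\nu$ that occurs has differential degree at most $m$. The second inequality in \eqref{R} now gives
\[
\Delta(g_\beta)\ge\Delta(\omega_1)-m(\tau+2\eta\delta)\ge\Delta(\omega)-m(\tau+2\eta\delta).
\]
Moreover $w_*(g_\beta)+\Delta(\omega)\le w'(\omega)+2md\le\lambda d$. The terms of $g_\beta$ of degree greater than $\lambda$ in $z$ have $w'\ge w_*>\lambda d$. Discarding them leaves a polynomial $g$ in $z$, of degree at most $\lambda$ and with coefficients in $P_{2m}(S_0)$, such that
\begin{equation}\label{g}
w_*(g)\le\lambda d,\qquad\Delta(\omega)\le\Delta(g)+m(\tau+2\eta\delta).
\end{equation}

\emph{Step 2: the leading coefficient.} Write $g=\sum g_iz'^i$. Let $\mu$ be the largest index with $w_1(g_\mu)+\mu\sigma_0=w_*(g)$, so that $w_1(g_\mu)\le(\lambda-\mu)d$. Let $\partial^{(i)}$ denote the Hasse derivatives in $z$, and consider
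\[
c=a^{\lfloor\lambda\rfloor}\,(\partial^{(\mu)}g)\big|_{z=b/a}
=a^{\lfloor\lambda\rfloor}\sum_{i\ge\mu}\binom i\mu g_i\,(b'/a)^{i-\mu}.
\]
The first expression shows that $c\in P_{2m+\lambda s}(S_0)$. In the second, the terms with $i>\mu$ have larger $w_1$ than $g_\mu$. Hence $w_1(c)\le2\lambda d$ and $\ord_1g_\mu\le\ord_1c$. By \eqref{base} and $m\le\lambda/M$,
\[
\ord_1g_\mu+2m\le\lambda\big(\tfrac1{800}+Cs+\tfrac{4C}M\big)\le\eta\lambda .
\]
Since $w'(g)\le w'(g_\mu)+\mu\sigma$, it follows from \eqref{slope} that
\begin{equation}\label{light}
\Delta(g)\le\mu\tau+\eta\lambda\delta .
\end{equation}

\emph{Step 3: a Frobenius root.} Suppose $\mu>\frac34\lambda$. For large $q$, put
\[
N=\lfloor(2q-1)/\lambda\rfloor,\qquad j=2q-1-N\mu,\qquad G=\Lambda^jg^N=\sum G_iz'^i .
\]
Then $0\le j\le q/2$ and $N(\lambda-\mu)\le q/2$. In particular $\deg G<3q-1$. Modulo $p$, the binomial coefficient $\binom i{q-1}$ is $1$ if $i\equiv-1\pmod q$, and is $0$ otherwise. Therefore
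\[
\partial^{(q-1)}G=G_{2q-1}\,z'^q+G_{q-1}=\widetilde\Lambda^{\,q}
\]
for a linear form $\widetilde\Lambda=\tilde az-\tilde b$.

We check that $\widetilde\Lambda$ is admissible. Computing in the variable $z$ shows that $\tilde a,\tilde b\in P_s(S_0)$, because $(js+2mN)/q\le s/2+4/M=s$. By \eqref{lambda}, the largest index at which $G$ attains $w_*(G)$ is $j+N\mu=2q-1$. Consequently,
\[
q\,w_1(\tilde a)=j\,w_1(a)+Nw_1(g_\mu)\le qd,\qquad
w_1(\tilde b-\phi\tilde a)\ge w_1(\tilde a)+\sigma_0 .
\]
As $w_1(\phi)\ge d$, this proves admissibility.

On the other hand,
\[
q\,w'(\widetilde\Lambda)\ge w'(G)-(q-1)\sigma
\ge q\,w_1(\tilde a)+(2q-1)\sigma_0+N\Delta(g)-(q-1)\sigma .
\]
Comparing with Lemma \ref{bound} gives $(N/q)\,\Delta(g)\le\tau+3\eta\delta$. Letting $q\to\infty$, we find
\[
\Delta(g)\le\tfrac12\lambda(\tau+3\eta\delta).
\]
If instead $\mu\le\frac34\lambda$, we use \eqref{light}. In both cases $\Delta(g)\le\frac34\lambda\tau+\frac32\eta\lambda\delta$. The lemma follows from \eqref{g} and $m\le\lambda/25600$.
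\end{proof}

\begin{proof}[End of the proof of Proposition \ref{step}]
Take a monomial in the $w'$-initial form of $\omega$, of degree $i$ in $y$ and degree $j$ in $z'$. Its $w_*$-value is at least $w_*(\omega)$, so $i\delta+j\tau\le\Delta(\omega)$. Also $j\sigma\le w'(\omega)$, so $j\le\lambda$.

If $\frac1{10}\delta\le\tau\le\frac{11}{10}\delta$, then Lemma \ref{key} gives
\[
i+j\le\Delta(\omega)/\min(\delta,\tau)\le0.851\,\lambda\le\tfrac67\lambda,
\]
and Lemma \ref{order}(i) applies. If $\tau<\frac1{10}\delta$, then $z'$ is extremal and prepared, and $i\le\lambda/10$. Lemma \ref{order}(ii) then gives $\ord'\omega\le\frac35\lambda$.
\end{proof}

\section{Proof of uniform order reduction}\label{sec:uniform}

We now prove Theorem \ref{uniform}. Put $L=2\ell$. Decreasing $\varepsilon$ enlarges $J_m(S)$, so we may assume $10M\varepsilon\le1/L$.

We may also assume that some $t_i$ has value at most $\ell$. Otherwise some $y_j$ does, and we first blow up with weight $v(y_j)$ on $y_j$ alone, at cost at most $\ell$. This assumption persists under refinement.

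\subsection{Rounds}

A \emph{round} starts from a chart $S^{(i)}$, where $S^{(0)}=S$. If this chart has no ordinary variable, we are done. Otherwise, apply Lemma \ref{generic} to write it as $S_0[[z]]$, and let $d=v(z)$. As long as $d<L$, apply Proposition \ref{step}. In case (a), repeat with $S_2[[z']]$ and $\frac{21}{20}d$.

Either we reach a chart whose last variable has value at least $L$, or case (b) occurs with some parameter $d_i<L$. In the second case the round is \emph{complete}, and $S^{(i+1)}$ is the resulting chart. Summing a geometric series shows that a complete round costs at most $34000\,Cd_i$, and an incomplete one at most $34000\,CL$.

Let $0\neq\omega\in J_m(S)$. Write $W_i$ and $\mu_i$ for its $w$-value and order on $S^{(i)}$. After a complete round,
\begin{align}
\mu_{i+1}&\le W_{i+1}/d_i+Mm,\label{abs}\\
\mu_{i+1}&\le\tfrac9{10}\mu_i+10^5Cm+M\varepsilon W_i .\label{rel}
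\end{align}
The first inequality is immediate from Proposition \ref{step}(b).

For the second, let $g$ be a coefficient of $\omega$ on $S^{(i)}$ which attains $(W_i,\mu_i)$. By Lemma \ref{generic}, the coefficient of $z^{\mu_i}$ in $g$ has order $0$ and value $W_i$. This remains true after refining $S_0$, and after translating $z$ by an element with $w>0$. So on $S^{(i+1)}$ we have $w(g)\le W_i+\frac{21}{20}d_i\mu_i$. Lemma \ref{cost} gives
\[
W_{i+1}-W_i\le\tfrac{21}{20}d_i\mu_i+34000\,Cd_im .
\]
Let $t^a$ be the monomial of value $W_i$ occurring in $\omega$ on $S^{(i)}$. Its denominator has value at most $m/\varepsilon$, so $t^{-a}\omega\in J_{2m+\varepsilon W_i}(S^{(i)})$. Applying Proposition \ref{step}(b) to $t^{-a}\omega$ yields \eqref{rel}, since $\frac67\cdot\frac{21}{20}=\frac9{10}$ and $34000\,C+2M\le10^5C$.

\subsection{Termination}

Stop after $I$ complete rounds, as soon as $d_i\ge(\frac9{10})^{I-1-i}L$ for some $i<I$. Since $d_0>0$, this happens eventually unless we finish earlier or a round is incomplete. Combining \eqref{abs} for this $i$ with \eqref{rel} for the later rounds gives
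\[
\mu_I\le W_I/L+10^6Cm+10M\varepsilon W_I\le W_I/\ell+C_hm,
\]
as required.

If a round is incomplete, we have a chart $S_0[[z]]$ with $v(z)\ge L$. Refine $S_0$ by the induction hypothesis, with parameter $L$. Then blow up with a weight in $[L,2L]$ on $z$ alone: take $v(z)$ if it is at most $2L$, and a multiple of some $v(t_i)\le\ell$ otherwise. The coefficients of $\omega$ with respect to $z$ and its jets lie in $J_m(S_0)$. Those occurring in the initial form have order at most $w'(\omega)/L+Cm$, and the initial form has degree at most $w'(\omega)/L$ in $z$. Lemma \ref{order}(iii) gives $\ord'\omega\le w'(\omega)/\ell+Cm$.

It remains to bound the cost. Suppose $I$ rounds were completed. As we did not stop earlier, $d_i<(\frac9{10})^{I-2-i}L$ for $i\le I-2$. Also $d_{I-1}<L$, so $\sum d_i\le11L$. The total cost is at most
\[
\ell+12\cdot34000\,CL+CL+2L\le10^6C\ell=C_h\ell .
\]
This proves Theorem \ref{uniform}. \qed

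\section{Log discrepancies}\label{sec:disc}

\subsection{Hypersurfaces}

The next proposition lets us pass from a singular variety to a chart. We identify $df$ with $D^{(1,0,\dots)}f\in J_1(S)$.

\begin{proposition}\label{hyper}
Let $S$ have at most $h$ ordinary variables, with $p>C_h$. Let $f\in S$ satisfy $v(f)=\infty$, and assume that some coefficient $g$ of $df$ has finite value. Then $f$ has order $1$ on some refinement of $S$.
\end{proposition}

\begin{proof}
By Lemma \ref{cost}, the hypotheses persist under refinement. They also persist when $f$ is divided by a unit or by a monomial in $t$. They imply $\ord f\ge1$, so the case $h=0$ is vacuous. We use induction on $h$.

Apply Theorem \ref{uniform} with $\ell>v(g)$. By Lemma \ref{cost}, $w'(f)\le w'(df)\le v(g)+C_h\ell$. Hence $\ord'f\le C_h<p$. It now suffices to lower the order $\mu$ of $f$ when $2\le\mu<p$, and for this Zariski's argument applies. After a Perron transform, Lemma \ref{generic}, Weierstrass preparation and a Tschirnhaus substitution, we may assume
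\[
f=z^\mu+a_2z^{\mu-2}+\dots+a_\mu,\qquad a_i\in S_0 .
\]

Suppose all $v(a_i)$ are infinite. Then $v(z)=\infty$, so $da_\mu$ has a coefficient of finite value. By induction, refine $S_0$ so that $\ord a_\mu=1$. Blow up with a weight greater than $w(a_\mu)$ on $z$ alone. Then $f$ has order $1$.

Otherwise, let $\beta=\min v(a_i)/i<\infty$. Since $v(f)=\infty$, we have $v(z)\ge\beta$. Let $\sigma=v(z)$ if this is finite, and let $\sigma>\beta$ be the value of a monomial otherwise. By Theorem \ref{uniform}, refine $S_0$ so that each $a_i$ has order $0$ or satisfies $w(a_i)>\mu\sigma$. Blow up with weight $\sigma$ on $z$ alone. All coefficients of the initial form of $f$ have order $0$. If $\sigma>\beta$, this form has degree less than $\mu$. If $\sigma=\beta$, its restriction to $y=0$ is monic, differs from $z^\mu$, and has no term in $z^{\mu-1}$, so it has no root of multiplicity $\mu$. In both cases the order drops, by Lemma \ref{order}(iii).
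\end{proof}

\subsection{Cartier maps on charts}

On a chart, put $\Omega=d\log x\wedge d\log t\wedge dy$. The Cartier operator $\mathcal C$ defines a $p^{-1}$-linear map $\Tr$ by $\mathcal C(G\Omega)=\Tr(G)\,\Omega$. Explicitly, let $q=p^e$, and write $G=\sum G_\nu^q\,\mathbf e_\nu$, where $\mathbf e_\nu$ runs over the monomials in $x,t,y$ with exponents in $[0,q)$. Then $\Tr^e(G)$ is the coefficient $G_\nu$ of $\mathbf e_\nu=\prod y_j^{q-1}$. In particular,
\begin{equation}\label{wtrace}
q\,w(\Tr^eG)\ge w(G).
\end{equation}

Consider a map $\Psi=\Tr(H\,\cdot\,)$ with $H\in S[1/t]$. Operations (R1) and (R3) multiply $\Omega$ by a unit and a Laurent monomial in $t$, while (R2) replaces it by $\Omega\wedge d\log c$. So $\Psi$ extends to every refinement, with $H$ multiplied by a unit and a Laurent monomial.

Given numbers $A_e$, defined for large $e$, we say that $\Psi$ is \emph{bounded by $(A_e)$} if
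\begin{equation}\label{bounded}
v(G)\le q\,v(\Psi^eG)+(q-1)A_e\qquad\text{for all }G\in S[1/t].
\end{equation}
This inequality passes to fractions $G/G_1$ with $v(G_1)<\infty$, because $\Psi^e(G/G_1)=\Psi^e(GG_1^{q-1})/G_1$. It passes to polynomials in a new constant, because $\Psi^e(\sum G_ic^i)=\sum\Psi^e(G_{qi})c^i$. It passes to completions by continuity. Hence boundedness is preserved by refinements.

The following lemma is a logarithmic form of the familiar bound for the $F$-pure threshold in terms of the order (cf.\ \cite{TW04}).

\begin{lemma}\label{izumi}
Let $\Psi=\Tr(H\,\cdot\,)$ be bounded by $(A_e)$, where $H$ is a unit times a Laurent monomial in $t$. Assume that $\gamma=\limsup A_e+v(H)/(p-1)$ is finite. Then
\[
v(g)\le w(g)+\gamma\ord g\qquad\text{for all }0\neq g\in S.
\]
\end{lemma}

\begin{proof}
We may assume $\mu=\ord g\ge1$. Put $\gamma_e=A_e+v(H)/(p-1)$. Since $\Psi^e=\Tr^e(H^{(q-1)/(p-1)}\,\cdot\,)$, the map $\Tr$ is bounded by $(\gamma_e)$.

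Let $N=\lfloor(q-1)/\mu\rfloor$, and choose a term $G_\nu^q\mathbf e_\nu$ of $g^N$ on which $(w,\ord)$ is least. As $N\mu<q$, the element $G_\nu$ has order $0$. Hence $q\,v(G_\nu)=Nw(g)-w(\mathbf e_\nu)$. The element $G=g^N\prod y_j^{q-1}/\mathbf e_\nu$ lies in $S[1/t]$, and satisfies
\[
\Tr^eG=G_\nu,\qquad v(G)\ge Nv(g)-w(\mathbf e_\nu).
\]
Thus $N(v(g)-w(g))\le(q-1)\gamma_e$. Let $e\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{descent}}

Since $k$ is perfect, we can write $K=\Frac\big(k[X_0,\dots,X_n]/(f)\big)$, with $f$ irreducible and $df\not\equiv0\pmod f$. After inverting some of the generators, we may assume $v(X_i)\ge0$. Let $\Psi$ be the Cartier map of $dX_0\wedge\dots\wedge dX_n$, precomposed with multiplication by $f^{p-1}$. It preserves $(f)$, and induces on $K$ the Cartier map $\Phi\neq0$ of the Poincar\'e residue form. Put $A_e=A_e(v,\Phi)$, which is finite for large $e$.

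\emph{Step 1: embedding in a chart.} The valuation $v$ gives a semivaluation on $k[X_0,\dots,X_n]$ with $v(f)=\infty$. As $v$ is nontrivial, some regular parameter at its center has finite value. Taking this parameter as $t_1$ makes the completed local ring into a chart with at most $n$ ordinary variables. On this chart, $\Psi$ is bounded by $(A_e)$.

By Proposition \ref{hyper} and a Perron transform, we can refine so that $f=t^af_1$, where $f_1$ is an ordinary variable. Then $\Psi=\Tr(Hf_1^{p-1}\,\cdot\,)$, with $H$ a unit times a Laurent monomial. Since $v(f_1)=\infty$, the quotient by $f_1$ is a chart $S$. It receives $k[X_0,\dots,X_n]/(f)$ by a map which preserves $v$, and is therefore injective. The map induced by $\Psi$ on $S$ is $\Tr(H\,\cdot\,)$. It extends $\Phi$ and is bounded by $(A_e)$.

Choose non-zero generators of the coordinate ring of an affine neighbourhood of $\zeta$, and a local equation $g_0$ at $\zeta$ for a Cartier multiple of $B_\Phi-B$. Each of these is a quotient of elements of $S$ of finite value. By Theorem \ref{uniform} with a large parameter, followed by a Perron transform, we may assume that each is a unit times a Laurent monomial, and that the generators lie in $S$. Then $\mathcal O_{X,\zeta}\subset S$.

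\emph{Step 2: the valuation $u$.} We may increase $\ell$, so assume $\ell\ge v(\fm_S)$. Let $S\to S'$ be given by Theorem \ref{uniform}, and let $u$ be the restriction of $w'$ to $K$. On $S'$, the extension of $\Phi$ is $\Tr(H'\,\cdot\,)$, with $H'$ a unit times a Laurent monomial. Put
\[
\gamma=A(v,\Phi)+\frac{v(H')}{p-1}.
\]
By \eqref{wtrace}, $A(u,\Phi)\le-v(H')/(p-1)=A(v,\Phi)-\gamma$. For $0\ne g\in\mathcal O_{X,\zeta}$, Lemma \ref{izumi} and Theorem \ref{uniform} give
\[
u(g)\le v(g)\le u(g)+\gamma\ord'g,\qquad \ord'g\le u(g)/\ell .
\]
Once we know that $\gamma>0$, it follows that $u\le v\le(1+\gamma/\ell)u$ on $\mathcal O_{X,\zeta}$, so $u$ has center $\zeta$. Since $u(g_0)=v(g_0)$, we then also have $A_{X,B}(u)\le A_{X,B}(v)-\gamma$.

\emph{Step 3: positivity of $\gamma$.} If $S'$ has an ordinary variable $y$, then Lemma \ref{izumi} gives $\gamma\ge v(y)>0$.

Suppose instead that $S'=\kappa'[[t_1,\dots,t_r]]$, and let $c_1,\dots,c_N$ be all the constants adjoined along the way. Then $r+\trdeg_k\kappa'=n+N$. Completions and weighted blow-ups change neither the value group nor the residue field of $v$. Each operation (R2) keeps the value group, and adds one transcendental element to the residue field. So the valuation $v$ of $K$ has rational rank at least $r$, and its residue field has transcendence degree at least $n-r$. Thus $v$ is Abhyankar, hence quasi-monomial, contrary to the hypothesis. \qed

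\end{document}
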